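\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\js}{\langle s\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Part}[2]{\par\smallskip\noindent\textbf{Part #1:} #2.\par}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\title[Stability of membranes asymptotic to quadratic cones]
{Global stability of relativistic membranes asymptotic to quadratic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study timelike minimal hypersurfaces in Minkowski space near the stationary solutions given by the smooth minimal hypersurfaces asymptotic to the Simons cone, or to another quadratic cone. Division by the Jacobi field of dilations turns the linearized problem into a wave equation of ``fractional dimension'' $A\geq3$. From bounds on its Green function and a multiplier estimate we obtain time-integrable local decay, although the background has trapped geodesics. It follows that the Hardt--Simon leaves of all area-minimizing quadratic cones are asymptotically stable under small localized perturbations, with no symmetry assumption and no codimension condition. The result starts in $\R^8$, and it covers every member of the family whose Jacobi operator is nonnegative.
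\end{abstract}

\maketitle

\section{Introduction}

This paper concerns timelike hypersurfaces of vanishing mean curvature, or relativistic membranes, in the Minkowski space $\R^{1+(n+1)}$. Each minimal hypersurface $\Sigma\subset\R^{n+1}$ gives a stationary solution $\R\times\Sigma$. Let $\nu$ be its unit normal and $B$ its second fundamental form. The normal graph $(t,X)\mapsto(t,X+\psi(t,X)\nu(X))$ has vanishing mean curvature when
\begin{equation}\label{Eq:main}
\begin{cases}
\partial_t^2\psi+H\psi=F[\psi],\quad H:=-\Delta_\Sigma-|B|^2,\quad (t,X)\in\R_+\times\Sigma,\\
\psi(0)=\psi_0,\quad \psi_t(0)=\psi_1.
\end{cases}
\end{equation}
Here $F[\psi]$ is quasilinear and vanishes to second order; it is computed in Section \ref{Se:2}. The question is for which $\Sigma$ all small localized data produce global solutions that return to $\Sigma$.

For a hyperplane this was proved by Brendle \cite{Br} for $n\geq3$ and by Lindblad \cite{Li} for $n=2$. Throughout, $x\lesssim y$ means $x\le Cy$ with a constant that does not depend on the data or on the time interval, $x\approx y$ means that both $x\lesssim y$ and $y\lesssim x$ hold, and $\langle x\rangle=\sqrt{1+x^2}$.

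Among non-flat hypersurfaces, the catenoid has received most attention. After the work of Krieger and Lindblad \cite{KL}, Donninger, Krieger, Szeftel and Wong \cite{DKSW} proved its codimension one stability in a symmetry class. The symmetry was removed by L\"uhrmann, Oh and Shahshahani \cite{LOS} for $n\geq5$, by Oh and Shahshahani \cite{OS} for $n=3$, and by Tang \cite{Ta} for $n=4$. See \cite{LOS} also for a result on symmetric perturbations of the helicoid. In all these cases $H$ has a negative eigenvalue, so the data must be restricted.

In high dimensions there are non-flat hypersurfaces with $H\geq0$. Let $p,q\geq1$, $n=p+q+1$, and consider the quadratic cone
\[
C_{p,q}=\{(X',X'')\in\R^{p+1}\times\R^{q+1}:\ q|X'|^2=p|X''|^2\}.
\]
The case $p=q$ is the Simons cone. The cone $C_{p,q}$ minimizes area exactly when $n\geq8$, or $n=7$ and $p,q\geq2$ \cite{Si,BDG,La,Sm}. Let $\Sigma_{p,q}$ be the complete $O(p+1)\times O(q+1)$ invariant minimal hypersurface through $\Sp^p\times\{0\}$. By a theorem of Mazet \cite{Ma}, up to similarities, $\Sigma_{p,q}$ and $\Sigma_{q,p}$ are the only smooth minimal hypersurfaces asymptotic to $C_{p,q}$. When the cone is minimizing, their dilates are the leaves of the foliation of Bombieri--De Giorgi--Giusti and Hardt--Simon \cite{BDG,HS}.

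The closest work on the dynamics near these leaves is that of Bahouri, Marachli and Perelman \cite{BMP}. They constructed symmetric membranes that blow up in finite time by concentrating a leaf at the vertex of the Simons cone. Yan and Li \cite{YL} raised the stability of non-planar minimal hypersurfaces in high dimensions as a problem, with the Simons cone as their example. To our knowledge, the stability of the leaves has remained open, even for symmetric data, and no non-flat stationary membrane was known to be stable under all small localized perturbations.

One difficulty is that the potential is not of short range. If $s$ denotes the distance in $\Sigma_{p,q}$ to $\Sp^p\times\{0\}$, then $-|B|^2\sim Vs^{-2}$ with $V=-(n-1)$. For radial semilinear waves with the potential $Vr^{-2}$, Dai, Fang and Wang \cite{DFW} divided the unknown by $r^{(A-n)/2}$ and studied the fundamental solution of the resulting wave equation in the ``fractional dimension'' $A=2+\sqrt{(n-2)^2+4V}$. We follow this idea. In our problem
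\begin{equation}\label{Eq:A}
A=2+\sqrt{(n-2)^2-4(n-1)},
\end{equation}
so that $A=3$ for $n=7$ and $A>3$ for $n\geq8$. The power of $r$ is replaced by the Jacobi field $\phi=X\cdot\nu\approx\js^{(A-n)/2}$. For $\psi=\phi u$, the radial part of $-H$ becomes
\[
L=\partial_s^2+m(s)\partial_s,\qquad m(s)=\frac{A-1}{s}+O(s^{-2})\quad(s\to\infty).
\]

To state the result, we need some vector fields on $\R\times\Sigma$. Let $\bar D=(D_1,\dots,D_{n+1})$ be the tangential projections of the coordinate vectors of $\R^{n+1}$, and let $\Omega$ be the standard generators of the rotations of $\R^{p+1}$ and of $\R^{q+1}$. We put $D_0=\partial_t$ and
\begin{gather*}
D=(\partial_t,\bar D),\quad \Gamma=(\partial_t,\Omega),\quad \bar Z=(\bar D,\Omega),\quad Z=(\partial_t,\bar D,\Omega),\\
|v|_j=\sum_{|\alpha|\le j}|Z^\alpha v|,\qquad z=(\js^{-1}\psi,D\psi).
\end{gather*}
Here $Z^\alpha$ is an ordered product of $|\alpha|$ fields. A norm without subscript is that of $L^2(\Sigma)$.

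\begin{theorem}\label{Th:M}
Let $\Sigma=\Sigma_{p,q}$ with
\begin{equation}\label{Eq:pq}
n=p+q+1\geq7,\qquad (p,q)\neq(5,1),
\end{equation}
and let $N=2n+14$. There is $\varepsilon_0=\varepsilon_0(p,q)>0$ with the following property. If $\psi_0,\psi_1\in C_0^\infty(\Sigma)$ and
\[
\varepsilon:=\sum_{|\alpha|\le N+1}\|\js\bar Z^\alpha\psi_0\|+\sum_{|\alpha|\le N}\|\js\bar Z^\alpha\psi_1\|\le\varepsilon_0,
\]
then \eqref{Eq:main} has a unique global smooth solution. Its graph is timelike, and
\begin{gather}
\sup_{t\geq0}\big\||z|_N\big\|+\big\|\jt\js^{-2}|\psi|_{N-6}\big\|_{L^2(\R_+\times\Sigma)}\lesssim\varepsilon,\label{Eq:M1}\\
|\psi|_{n+7}\lesssim\varepsilon\jt^{-1}\js^{-\frac{n-5}{2}}.\label{Eq:M2}
\end{gather}
Moreover, there is a finite energy solution of $\partial_t^2\psi_++H\psi_+=0$ such that
\begin{equation}\label{Eq:M3}
\|D(\psi-\psi_+)(t)\|\lesssim\varepsilon^2\jt^{-1/2}.
\end{equation}
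The constants depend only on $p$ and $q$, and not on the support of the data.
\end{theorem}

\begin{remark}
Since $p$ and $q$ may be exchanged, the theorem covers the leaves on both sides of every area-minimizing quadratic cone. It also covers $\Sigma_{1,5}$. The membrane converges to $\Sigma$ itself, with no adjustment of position, velocity or scale.
\end{remark}

\begin{remark}
If \eqref{Eq:pq} fails, then $H$ has negative spectrum, and the linearized equation has exponentially growing solutions. Indeed, suppose $H\geq0$. By Sturm comparison $\phi$ has no zero. The dilates of $\Sigma_{p,q}$ then foliate one side of the cone, which therefore minimizes area on that side. For $n\le6$ this contradicts the instability of the cone \cite{Si}. For $(p,q)=(5,1)$, the other side is foliated by the dilates of $\Sigma_{1,5}$, so $C_{5,1}$ would be minimizing, and it is not.
\end{remark}

The main step of the proof is a time-weighted local decay estimate for the linearized equation. Unlike in \cite{DFW}, there is no explicit kernel, the data are not symmetric, and the geodesics of $\Sp^p\times\{0\}$ are trapped. After the change of unknown, however, each spherical harmonic contributes a repulsive potential. A Morawetz multiplier then handles all but finitely many harmonics, with a polynomial loss. For the remaining ones we bound the Green function in three zones, using that $A\geq3$. The time weight comes from the scaling field, applied to a time primitive of the solution. Such primitives go back to Morawetz \cite{Mo}; for the use of scaling together with local energy estimates, see \cite{MTT}.

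The nonlinear argument combines local decay with the spatial decay given by rotations, as in \cite{KSS,MS}. The loss of derivatives is absorbed by pairing decay at low order with energy estimates at high order, as in \cite{KP}. The weights in the linear estimate cost three powers of $s$, while the Sobolev inequality gains $(n-1)/2$ powers. Thus the argument closes precisely for $n\geq7$.

We do not expect the rate in \eqref{Eq:M2} to be optimal. We also do not treat the singular cone itself, other minimizing cones, or entire minimal graphs.

Section \ref{Se:2} describes the geometry of $\Sigma$ and the structure of \eqref{Eq:main}. The linear estimate is proved in Section \ref{Se:3}, and Theorem \ref{Th:M} in Section \ref{Se:4}.

\section{Some preparations}\label{Se:2}

From now on we assume \eqref{Eq:pq} and write $\Sigma=\Sigma_{p,q}$.

\subsection{The stationary hypersurface}
Near $\Sp^p\times\{0\}$ we have $\Sigma=\{|X'|=f(|X''|)\}$, where $f=f(b)$ is the smooth even solution of
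\begin{equation}\label{Eq:f}
\frac{f''}{1+f'^2}+\frac qbf'-\frac pf=0,\qquad f(0)=1,\quad f'(0)=0.
\end{equation}
Its local existence is classical, see \cite{BDG,Ma}, and $f''(0)=p/(q+1)$. We parametrize the curve $(a,b)=(f(b),b)$ by the arclength $s$ from $b=0$. Then $a(s)$ is smooth and even, $b(s)$ is smooth and odd, and
\[
X=(a\omega_1,b\omega_2),\quad \nu=(b'\omega_1,-a'\omega_2),\quad \phi=X\cdot\nu=ab'-ba',
\]
with $(\omega_1,\omega_2)\in\Sp^p\times\Sp^q$. Except on $f$ and on the function $\beta$ below, a prime means $\partial_s$. The metric is $\mathrm{d}s^2+a^2g_{\Sp^p}+b^2g_{\Sp^q}$. Dilations preserve minimality, so $H\phi=0$. We set
\[
w:=a^pb^q\phi^2,\qquad m:=w'/w.
\]

\begin{lemma}\label{Le:geo}
The solution $f$ is global and $\phi>0$. For $s>0$ and every $j\geq0$,
\begin{gather}
a\approx\js,\quad b\approx s,\quad a'\approx s\js^{-1},\quad b'\approx1,\quad |\partial_s^ja|+|\partial_s^jb|\lesssim\js^{1-j},\label{Eq:g1}\\
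|a-sa'|\lesssim1,\qquad |b-sb'|\lesssim s^3\js^{-3},\qquad |\phi'|\lesssim\js^{-1}\phi,\label{Eq:g2}\\
w\approx s^q\js^{A-1-q},\qquad |\partial_s^j(sm-A+1)|\lesssim\js^{-1-j}.\label{Eq:g3}
\end{gather}
The function $sm$ is smooth and even at $s=0$.
\end{lemma}

Statements of this type are known, see \cite{HS,Ve,Da}. We give a proof, because the exact exponent in \eqref{Eq:g3} is essential here.

\begin{proof}[Proof of Lemma \ref{Le:geo}]
\Part{1}{An invariant region}
Let $\xi=\sqrt{p/q}\,b/f$ and $\eta=\sqrt{q/p}\,f'$, and let a dot denote the derivative in $\theta=\ln b$. Then \eqref{Eq:f} becomes
\[
\dot\xi=\xi(1-\xi\eta),\qquad \dot\eta=(q+p\eta^2)(\xi-\eta).
\]
As $b\to0$ we have $(\xi,\eta)\to(0,0)$ and $\xi/\eta\to1+1/q$. Take $c=3/2$ if $q\geq2$, and $c=5/2$ if $q=1$. Define
\[
\beta(\eta)=\frac{(1+c)\eta}{1+c\eta},\qquad \mathcal D=\{0<\eta<1,\ \eta<\xi<\beta(\eta)\}.
\]
Since $cq>1$, the trajectory starts in $\mathcal D$. On the arc $\xi=\eta$ we have $\dot\xi>0=\dot\eta$. On the arc $\xi=\beta(\eta)$, the inequality $\dot\xi<\beta'\dot\eta$ is equivalent to
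\begin{equation}\label{Eq:bar}
(1+(1+c)\eta)(1+c\eta)<c(q+p\eta^2).
\end{equation}
If $q\geq2$, then $q+p\eta^2\geq2+4\eta^2$, and \eqref{Eq:bar} follows from $9\eta^2-16\eta+8>0$. If $q=1$, then $p\geq6$, and it follows from $25\eta^2-24\eta+6>0$. Both quadratics have negative discriminant.

So the trajectory stays in $\mathcal D$. There $\xi$ and $\eta$ increase, and hence both tend to $1$. In particular $f$ is global, $f''>0$, and $\phi=a(1-\xi\eta)(1+f'^2)^{-1/2}>0$.

\Part{2}{The rate of convergence}
Let $\zeta=1-\xi$ and $\kappa=(1-\eta)/\zeta$. In $\mathcal D$ we have $1<\kappa<1+c$. These variables solve the polynomial system
\[
\dot\zeta=-\xi(1+\xi\kappa)\zeta,\qquad \dot\kappa=\kappa\xi(1+\xi\kappa)-(q+p\eta^2)(\kappa-1).
\]
The first equation gives $\zeta=O(e^{-3\theta/2})$. At $\zeta=0$, the right side of the second is $\kappa^2-(n-2)\kappa+n-1$. Its roots are $\gamma:=(n-A)/2$ and $\gamma_+:=\gamma+A-2$. Thus
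\[
\frac{\mathrm d}{\mathrm d\theta}(\kappa-\gamma)=-(\gamma_+-\kappa)(\kappa-\gamma)+O(e^{-3\theta/2}).
\]
We have $\gamma_+\geq3$, and $\gamma_+>4$ if $n\geq8$. So $\gamma_+>1+c$ in all cases, and $\kappa-\gamma$ decays exponentially. Then $\gamma_+-\kappa$ equals $A-2\geq1$ up to an integrable function, and therefore $\kappa-\gamma=O(e^{-\theta})$. All $\theta$-derivatives of $\zeta$ and $\kappa$ are polynomials in $(\zeta,\kappa-\gamma)$ without constant term, so they are $O(1/b)$ as well.

\Part{3}{Conclusion}
We have
\[
a=\sqrt{p/q}\,\frac b\xi,\qquad \frac{\mathrm ds}{\mathrm db}=\sqrt{1+p\eta^2/q},\qquad \phi=\frac{a\zeta(1+\xi\kappa)}{\sqrt{1+p\eta^2/q}}.
\]
Since $1-\eta=O(b^{-3/2})$, it follows that $s=\sqrt{1+p/q}\,b+O(1)$. By Part 2,
\[
\frac{\mathrm d\ln a}{\mathrm d\theta}=1+O(b^{-1}),\qquad \frac{\mathrm d\ln\phi}{\mathrm d\theta}=-\gamma+O(b^{-1}),\qquad \frac{\mathrm d\ln w}{\mathrm d\theta}=A-1+O(b^{-1}),
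\]
where we used $p+q-2\gamma=A-1$. The errors remain $O(b^{-1})$ under differentiation in $\theta$. This gives the estimates for large $s$. For bounded $s$ they follow from the parity of $a,b$ and from $f''>0$, $\phi>0$.
\end{proof}

\subsection{Vector fields and basic inequalities}
We have $D_i=\nabla X_i$ for $i\geq1$, and $\Delta_\Sigma X_i=0$. So the $D_i$ are skew-adjoint, $|\bar Dv|=|\nabla v|$, and $\Delta_\Sigma=\sum_{i\geq1}D_i^2$. The fields $\Gamma$ commute with $H$ and annihilate $s$. Each $[\Omega,D_i]$ is a combination of the fields $\bar D$ with constant coefficients.

We view $B$ as the symmetric matrix $(-D_i\nu_j)_{1\le i,j\le n+1}$. By \eqref{Eq:g1}, $\Sigma$ has bounded geometry, and
\begin{equation}\label{Eq:B}
|B|_j\lesssim\js^{-1},\qquad |\bar DB|_j\lesssim\js^{-2},\qquad |\js^r|_j\lesssim\js^r\quad(r\in\R).
\end{equation}
For functions of $s$ we write $\|\cdot\|_w$ and $(\cdot,\cdot)_w$ for the norm and the inner product of $L^2_w=L^2((0,\infty),w\dd s)$.

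\begin{lemma}\label{Le:basic}
For $u\in C_0^1([0,\infty))$ and $v\in C_0^\infty(\Sigma)$ we have
\begin{gather}
\|\js^{-1}u\|_w\lesssim\|u'\|_w,\qquad \|u\|_w^2\lesssim\|su\|_w\|u'\|_w,\label{Eq:Hardy}\\
\|\js^{-1}v\|^2+\|\nabla v\|^2\approx\int_\Sigma\big(|\nabla v|^2-|B|^2v^2\big),\label{Eq:coer}\\
\js^{\frac{n-1}2}|v|\lesssim\sum_{|\alpha|\le n}\|\bar Z^\alpha v\|.\label{Eq:Sob}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:basic}]
By \eqref{Eq:g3} and $A>2$,
\[
\int_0^s\langle\sigma\rangle^{-2}w\dd\sigma\lesssim\js^{-1}w(s),\qquad \int_0^sw\dd\sigma\lesssim sw(s).
\]
Integration by parts and the Cauchy--Schwarz inequality give \eqref{Eq:Hardy}.

Since $H\phi=0$, the right side of \eqref{Eq:coer} equals $\int_\Sigma\phi^2|\nabla(v/\phi)|^2$. By \eqref{Eq:Hardy} it controls $\|\js^{-1}v\|^2$, and then it controls $\|\nabla v\|^2$ by \eqref{Eq:B}.

For $s\le2$, \eqref{Eq:Sob} is the usual Sobolev inequality. For $s\geq2$ we use the Sobolev inequality on $[s-1,s+1]\times\Sp^p\times\Sp^q$. There the volume density of $\Sigma$ is comparable to $s^{n-1}$, and $\partial_s$ is a combination of the fields $\bar D$ whose coefficients have bounded $\bar Z$-derivatives.
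\end{proof}

The next lemma recovers all derivatives from the commuting ones.

\begin{lemma}\label{Le:ell}
Let $\psi$ be smooth with compact support in space, and $F=\partial_t^2\psi+H\psi$. For $j\geq1$ and each time,
\begin{align}
\big\|\js^{-2}|\psi|_j\big\|&\lesssim\sum_{|\alpha|\le j+1}\|\js^{-2}\Gamma^\alpha\psi\|+\big\||F|_{j-1}\big\|,\label{Eq:e1}\\
\big\||z|_j\big\|&\lesssim\sum_{|\alpha|\le j}\|D\Gamma^\alpha\psi\|+\big\||F|_{j-1}\big\|.\label{Eq:e2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:ell}]
By the commutation relations, it suffices to estimate terms $\bar D^\beta v$ with $v=\Gamma^\alpha\psi$. Note that $Hv=-\partial_t^2v+\Gamma^\alpha F$.

For \eqref{Eq:e1} we have $|\alpha|+|\beta|\le j$. Choose $l$ with $2l\in\{|\beta|,|\beta|+1\}$. Interior elliptic estimates on unit balls give
\[
\|\js^{-2}\bar D^\beta v\|\lesssim\sum_{i\le l}\|\js^{-2}H^iv\|.
\]
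Since $H^iv-(-\partial_t^2)^iv=O(|F|_{j-1})$, this proves \eqref{Eq:e1}.

For \eqref{Eq:e2}, the terms $\js^{-1}\Gamma^\alpha\psi$ with $|\alpha|\le j$ are controlled by \eqref{Eq:coer}. In the remaining terms $|\alpha|+|\beta|\le j+1$, and either $|\beta|\geq1$ or $\Gamma^\alpha$ contains $\partial_t$. If $|\beta|\le1$ there is nothing to prove. For $l\geq0$ we use
\[
\sum_{1\le|\beta|\le l+2}\|\bar D^\beta v\|\lesssim\sum_{|\beta|\le l}\|\bar D^\beta Hv\|+\|\nabla v\|.
\]
With $\Delta_\Sigma$ in place of $H$, this follows from the interior estimate for $v$ minus its local mean, and the Poincar\'e inequality. The term $|B|^2v$ is then included by \eqref{Eq:B}, \eqref{Eq:coer} and induction on $l$. Now we substitute $Hv=-\partial_t^2v+\Gamma^\alpha F$. This produces terms of the same type with fewer fields $\bar D$, so \eqref{Eq:e2} follows by induction on $|\beta|$.
\end{proof}

\subsection{The structure of the nonlinearity}
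The metric induced on the normal graph is $-\mathrm dt^2+|(I-\psi B)\mathrm dX|^2+\mathrm d\psi^2$. Its volume density with respect to $\R\times\Sigma$ is $\ell(\psi B,D\psi)$, where
\begin{align*}
\ell(Q,v)&=\det(I-Q)\sqrt{1-v_0^2+|(I-Q)^{-1}\bar v|^2}\\
&=1-\tr Q+\tfrac12\big((\tr Q)^2-\tr Q^2+|\bar v|^2-v_0^2\big)+\ell_3(Q,v).
\end{align*}
Here $v=(v_0,\bar v)$, and $\ell_3$ is smooth near the origin and vanishes to third order. As $\tr B=0$ and the $D_i$ are skew-adjoint, the Euler--Lagrange equation is \eqref{Eq:main} with
\[
F[\psi]=\sum_{i=0}^{n+1}D_i\big[\partial_{v_i}\ell_3(\psi B,D\psi)\big]-B:\partial_Q\ell_3(\psi B,D\psi).
\]
Summing over repeated indices $0\le i,j\le n+1$, we can write
\begin{equation}\label{Eq:F}
F[\psi]=h^{ij}(X,z)D_iD_j\psi+\mathcal R(X,z),\qquad h^{ij}=h^{ji}=\partial_{v_i}\partial_{v_j}\ell_3(\psi B,D\psi).
\end{equation}
By \eqref{Eq:B}, for small $|z|$ the functions $h^{ij}$ and $\mathcal R$ are bounded together with all their derivatives in $z$ and along $\bar Z$. Also $h^{ij}$ vanishes at $z=0$, and $\mathcal R$ vanishes there to second order.

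\begin{lemma}\label{Le:F}
If $|z|_{N/2}$ is sufficiently small, then $F=F[\psi]$ satisfies
\begin{equation}\label{Eq:F1}
|F|_{N-1}+\sum_{|\alpha|\le N}\big|\Gamma^\alpha F-h^{ij}D_iD_j\Gamma^\alpha\psi\big|\lesssim|z|_{N/2}\,|z|_N.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:F}]
We apply the chain rule to \eqref{Eq:F} and use the commutation relations. Each resulting term is bounded by a product $|z|_{j_1}\cdots|z|_{j_l}$ with $l\geq2$, $\max j_i\le N$ and $\sum j_i\le N+1$. Since $N$ is even, at most one $j_i$ exceeds $N/2$.
\end{proof}

\section{Local decay in dimension $A\in[3,\infty)$}\label{Se:3}

The goal of this section is the following estimate. We write $L^2_T$ for $L^2([0,T])$.

\begin{lemma}\label{Le:lin}
Let $\psi\in C_0^\infty([0,T]\times\Sigma)$ and $F=\partial_t^2\psi+H\psi$. Then, uniformly in $T$,
\[
\|\jt\js^{-2}\psi\|_{L^2_TL^2}\lesssim\big\|\js|\psi|_5(0)\big\|+\big\|\jt\js|F|_4\big\|_{L^2_TL^2}.
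\]
\end{lemma}

\subsection{The equation in fractional dimension}
Let $Y$ belong to an orthonormal basis of $L^2(\Sp^p\times\Sp^q)$ made of products of real spherical harmonics, with $-\Delta_{\Sp^p}Y=\lambda Y$ and $-\Delta_{\Sp^q}Y=\mu Y$. We call $u(s)$, or $u(t,s)$, \emph{admissible} if $uY$ is smooth on $\Sigma$, or on $[0,T]\times\Sigma$. The coefficients of a smooth function in this basis are admissible. For admissible $u$, the functions $u$, $u'$ and $\mu s^{-1}u$ are bounded near $s=0$. As $w(0)=0$, no boundary terms at $s=0$ occur below.

For $\psi=\phi uY$ we have $\|\psi\|=\|u\|_w$ and $\partial_t^2\psi+H\psi=\phi\,(Pu)Y$, where
\[
P=\partial_t^2-L+W,\qquad L=w^{-1}\partial_sw\partial_s,\qquad W=\frac{\lambda}{a^2}+\frac{\mu}{b^2}.
\]
Let $\Lambda=1+\lambda+\mu$, and define
\begin{gather*}
\|u\|_{LE}=\|\js^{-1}u'\|_{L^2_TL^2_w}+\|\js^{-2}u\|_{L^2_TL^2_w},\qquad \|G\|_*=\|\js G\|_{L^2_TL^2_w},\\
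e_0[u]=\|u_t(0)\|_w+\|u'(0)\|_w+\|W^{1/2}u(0)\|_w.
\end{gather*}
All constants in this section are independent of $T$. Except in Lemma \ref{Le:G}, they are also independent of $Y$.

\subsection{Estimate for a repulsive potential}

\begin{lemma}\label{Le:Mor}
There is $K_0>0$ such that, if $0\le K\le K_0\le\lambda+\mu+K$, then every admissible $u$ with compact support satisfies
\[
\|u\|_{LE}\lesssim e_0[u]+\Lambda^{1/2}\|G\|_*,\qquad G:=Pu+K\js^{-3}u.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:Mor}]
Let $\widetilde W=W+K\js^{-3}$, and set
\[
E(t)=\|u_t\|_w^2+\|u'\|_w^2+\|\widetilde W^{1/2}u\|_w^2,\qquad E_*=\sup_{[0,T]}E.
\]

\Part{1}{The multiplier identity}
Let $\chi=\arctan s$, $d=\chi'+m\chi$ and $\mathcal M=\chi\partial_s+d/2$. The operator $\mathcal M$ is skew-adjoint on $L^2_w$. With $J=-\chi\widetilde W'$, integration by parts gives
\begin{equation}\label{Eq:id}
\frac{\mathrm d}{\mathrm dt}(u_t,\mathcal Mu)_w+\int_0^\infty\Big(\js^{-2}u'^2+\frac J2u^2-\frac{Ld}4u^2\Big)w\dd s=(G,\mathcal Mu)_w.
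\end{equation}
The function $d$ is smooth and even at $0$, and $|d|\lesssim\js^{-1}$. By \eqref{Eq:g3}, for large $s$,
\[
Ld=-\frac\pi2(A-1)(A-3)s^{-3}+O(s^{-4}).
\]
Since $A\geq3$, we get the one-sided bound $Ld\le C\js^{-4}$. By \eqref{Eq:g1},
\begin{equation}\label{Eq:J}
J=\chi\Big(\frac{2\lambda a'}{a^3}+\frac{2\mu b'}{b^3}+\frac{3Ks}{\js^5}\Big)\gtrsim(\lambda+\mu+K)\frac{s^2}{\js^6}+\frac{\mu}{s^2\js}.
\end{equation}
We apply the second inequality of \eqref{Eq:Hardy} to $\js^{-3}u$, and use $\js^{-4}=(1+s^2)\js^{-6}$. For each $\delta>0$ this gives
\[
\|\js^{-2}u\|_w^2\le\delta\|\js^{-1}u'\|_w^2+C_\delta\|s\js^{-3}u\|_w^2.
\]
So, if $K_0$ is large, the term with $Ld$ in \eqref{Eq:id} can be absorbed. We fix such a $K_0$. Since $|\mathcal Mu|\lesssim|u'|+\js^{-1}|u|$, integration in time and \eqref{Eq:Hardy} yield
\begin{equation}\label{Eq:bulk}
\mathcal B:=\|u\|_{LE}^2+\|J^{1/2}u\|_{L^2_TL^2_w}^2\lesssim E_*+\|G\|_*^2.
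\end{equation}

\Part{2}{The energy}
Let $\rho=\js^{-2}$. Multiplying the equation by $\rho u$, we find
\[
\int_0^T\!\!\int_0^\infty\rho u_t^2w=\Big[(u_t,\rho u)_w\Big]_0^T+\int_0^T\!\!\int_0^\infty\Big(\rho u'^2+\rho\widetilde Wu^2-\frac{L\rho}2u^2-\rho uG\Big)w.
\]
Here $|L\rho|\lesssim\js^{-4}$, and $\rho\widetilde W\lesssim\Lambda\js^{-4}+J$ by \eqref{Eq:J}. With \eqref{Eq:bulk} we get
\[
\|\js^{-1}u_t\|_{L^2_TL^2_w}^2\lesssim E_*+\Lambda\mathcal B+\|G\|_*^2\lesssim\Lambda(E_*+\|G\|_*^2).
\]
The energy identity now gives
\[
E_*\le E(0)+C\Lambda^{1/2}\|G\|_*(E_*+\|G\|_*^2)^{1/2}.
\]
Thus $E_*\lesssim E(0)+\Lambda\|G\|_*^2$. Since $E(0)\lesssim e_0[u]^2$ by \eqref{Eq:Hardy}, the lemma follows from \eqref{Eq:bulk}.
\end{proof}

\subsection{Estimate for the Green function}
With $K=0$, Lemma \ref{Le:Mor} covers all but finitely many harmonics. For the others we use the next lemma.

\begin{lemma}\label{Le:G}
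Fix $(\lambda,\mu)$, and let $\Im\tau>0$. Suppose that $u$ is admissible, $u,u'\in L^2_w$, and $(-L+W-\tau^2)u=G$ with $G$ compactly supported. Then, with constants independent of $\tau$,
\begin{equation}\label{Eq:G1}
w^{1/2}|u|\lesssim\min\{\js,|\tau|^{-1}\}\int_0^\infty w^{1/2}|G|\dd s.
\end{equation}
In particular, $\|\js^{-2}u\|_w\lesssim\|\js G\|_w$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:G}]
Let $y=w^{1/2}u$ and $g=w^{1/2}G$. Then
\[
-y''+Uy-\tau^2y=g,\qquad U=W+\frac{m'}2+\frac{m^2}4.
\]
There is $C_1\geq1$ with $|U|\le C_1s^{-2}$ and $|m|\le C_1s^{-1}$. Since $y\in H^2(1,\infty)$, both $y$ and $y'$ tend to $0$ at infinity. So the following quantities are finite:
\[
g_*=\|g\|_{L^1},\qquad M=|\tau|\sup_{s>0}|y|,\qquad \mathcal N=g_*+(Mg_*)^{1/2}.
\]

\Part{1}{The zone $s\geq R/|\tau|$, where $R=4C_1$}
By the equation,
\[
\partial_s\Re\big(\overline{i\tau u}\,wu'\big)=-\Im\tau\,\big(|u'|^2+W|u|^2+|\tau u|^2\big)w-\Re(\overline{i\tau y}\,g).
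\]
Integrating from $0$, we get the flux bound
\begin{equation}\label{Eq:flux}
\Re\big(\overline{i\tau u}\,wu'\big)\le Mg_*.
\end{equation}
The function $y_-=y'-i\tau y$ satisfies $y_-'+i\tau y_-=Uy-g$, and so
\[
y_-(s)=-\int_s^\infty e^{i\tau(\sigma-s)}(Uy-g)(\sigma)\dd\sigma.
\]
Let $M_R$ be the supremum of $|\tau y|$ over this zone. In the zone we have $|y_-|\le g_*+M_R/4$ and $|my|\le M_R/4$. Now $w^{1/2}u'=i\tau y+y_--my/2$, so \eqref{Eq:flux} gives
\[
M_R^2\le Mg_*+M_R(g_*+M_R/2).
\]
As $M_R\le M$, we obtain $M_R^2\le4Mg_*$. Hence $|y'|+|\tau y|\lesssim\mathcal N$ in this zone.

\Part{2}{The zone $\delta/|\tau|\le s\le R/|\tau|$}
Here $\delta\in(0,1)$ will be fixed in Part 3. In this zone
\[
|y''|\le(1+C_1\delta^{-2})|\tau|^2|y|+|g|,
\]
and its length is at most $R/|\tau|$. By Gronwall's inequality, $|y'|+|\tau y|\le C_\delta\mathcal N$.

\Part{3}{The zone $s\le s_*:=\delta/|\tau|$}
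Since $W\geq0$, the function $u_\epsilon=(|u|^2+\epsilon^2)^{1/2}$ satisfies $Lu_\epsilon\geq-|\tau|^2|u|-|G|$. We integrate this from $0$, then integrate once more from $s$ to $s_*$, and let $\epsilon\to0$. The result is
\[
|y(s)|\le\Big(\frac{w(s)}{w(s_*)}\Big)^{1/2}|y(s_*)|+\int_0^{s_*}k(s,\sigma)\big(|\tau|^2|y|+|g|\big)(\sigma)\dd\sigma,
\]
where
\[
k(s,\sigma)=\int_{\max\{s,\sigma\}}^{s_*}\frac{\sqrt{w(s)w(\sigma)}}{w(r)}\dd r.
\]
By \eqref{Eq:g3} and $A\geq3$, we have $w(\sigma)/w(r)\lesssim\langle\sigma\rangle^2/\langle r\rangle^2$ whenever $\sigma\le r$. With $\varpi(s)=\min\{\js,s_*\}$, this gives
\[
k(s,\sigma)\lesssim\int_{\max\{s,\sigma\}}^{s_*}\frac{\js\langle\sigma\rangle}{\langle r\rangle^2}\dd r\lesssim\varpi(s),\qquad \Big(\frac{w(s)}{w(s_*)}\Big)^{1/2}\lesssim\frac{\varpi(s)}{s_*}.
\]
So the finite quantity $y_*=\sup_{s\le s_*}|y|/\varpi$ satisfies
\[
y_*\le C\big(\delta^{-1}|\tau y(s_*)|+\delta^2y_*+g_*\big),
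\]
with $C$ independent of $\delta$. We fix $\delta$ so that $C\delta^2\le1/2$. By Part 2, $y_*\lesssim\mathcal N$.

The three parts together give $|y|\lesssim\min\{\js,|\tau|^{-1}\}\mathcal N$ for all $s$. In particular $M\lesssim g_*+(Mg_*)^{1/2}$, so $M\lesssim g_*$, and \eqref{Eq:G1} follows. The last assertion holds because $\js^{-1}\in L^2(0,\infty)$.
\end{proof}

\begin{lemma}\label{Le:LE}
For every $Y$ and every admissible $u$ with $\js^{-1}u(0)\in L^2_w$,
\begin{equation}\label{Eq:LE}
\|u\|_{LE}\lesssim e_0[u]+\Lambda^{1/2}\|Pu\|_*.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Le:LE}]
We may assume that $u$ has compact support. Indeed, cut off the data and $Pu$ at $s\approx R$. By finite speed of propagation the solution is unchanged for $s\le R-T$, and we can let $R\to\infty$. The term in $e_0$ where the derivative falls on the cutoff tends to $0$, because $\js^{-1}u(0)\in L^2_w$.

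If $\lambda+\mu\geq K_0$, then \eqref{Eq:LE} is Lemma \ref{Le:Mor} with $K=0$. Only finitely many pairs $(\lambda,\mu)$ remain. For these, let $v$ be the admissible solution of $Pv+K_0\js^{-3}v=Pu$ with the same data as $u$. By Lemma \ref{Le:Mor}, $\|v\|_{LE}$ is bounded by the right side of \eqref{Eq:LE}.

The difference $u-v$ has zero data, and $P(u-v)=K_0\js^{-3}v$. We extend this source by $0$ for $t>T$ and extend $u-v$ as a solution, whose $L^2_w$ norm grows at most linearly. Its transform $\int_0^\infty e^{i\tau t}(u-v)\dd t$ satisfies the hypotheses of Lemma \ref{Le:G} for $\Im\tau>0$; it is admissible by elliptic regularity on $\Sigma$. Using Plancherel's theorem on the line $\Im\tau=\epsilon$ and letting $\epsilon\to0$, we get
\[
\|\js^{-2}(u-v)\|_{L^2_TL^2_w}\lesssim\|\js^{-3}v\|_*\le\|v\|_{LE}.
\]
Hence $\|\js^{-3}u\|_*=\|\js^{-2}u\|_{L^2_TL^2_w}$ is bounded by the right side of \eqref{Eq:LE}. We conclude by applying Lemma \ref{Le:Mor} to $u$ with $K=K_0$.
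\end{proof}

\subsection{Proof of Lemma \ref{Le:lin}}
\Part{1}{The homogeneous solution}
Let $Pu=0$, with compactly supported admissible data $(u_0,u_1)$. We claim that
\begin{equation}\label{Eq:hom}
\|t\js^{-2}u\|_{L^2_TL^2_w}\lesssim\Lambda^{3/2}\mathcal I,\qquad \mathcal I:=\|u_0\|_w+\|su_0'\|_w+\|\js u_1\|_w.
\end{equation}
Complete the compactly supported admissible functions in the norm $\|v'\|_w+\|W^{1/2}v\|_w$. By \eqref{Eq:Hardy} and the Riesz representation theorem, the completion contains a solution of $(-L+W)\Psi_0=-u_1$ with
\[
\|\js^{-1}\Psi_0\|_w+\|\Psi_0'\|_w+\|W^{1/2}\Psi_0\|_w\lesssim\|\js u_1\|_w.
\]
It is admissible by elliptic regularity on $\Sigma$. The function $\Psi=\Psi_0+\int_0^tu\dd t'$ solves $P\Psi=0$ with data $(\Psi_0,u_0)$. So $\|\Psi\|_{LE}\lesssim\mathcal I$ by Lemma \ref{Le:LE}.

Let $S=t\partial_t+s\partial_s$, which is a smooth vector field on $\R\times\Sigma$. A direct computation gives
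\[
PS\Psi=(S+2)P\Psi+(sm)'\Psi'-(2W+sW')\Psi.
\]
By Lemma \ref{Le:geo}, $|(sm)'|\lesssim\js^{-2}$ and
\[
|2W+sW'|=\Big|2\lambda\frac{a-sa'}{a^3}+2\mu\frac{b-sb'}{b^3}\Big|\lesssim\Lambda\js^{-3}.
\]
Thus $\|PS\Psi\|_*\lesssim\Lambda\|\Psi\|_{LE}\lesssim\Lambda\mathcal I$.

The data of $S\Psi$ are $(s\Psi_0',\,u_0+su_0')$, and $\js^{-1}s\Psi_0'\in L^2_w$. From
\[
(s\Psi_0')'=(1-sm)\Psi_0'+sW\Psi_0+su_1,\qquad s^2W\lesssim\Lambda,
\]
we get $e_0[S\Psi]\lesssim\Lambda^{1/2}\mathcal I$. Lemma \ref{Le:LE} then gives $\|S\Psi\|_{LE}\lesssim\Lambda^{3/2}\mathcal I$. Since $tu=S\Psi-s\Psi'$, the left side of \eqref{Eq:hom} is at most $\|S\Psi\|_{LE}+\|\Psi\|_{LE}$. This proves \eqref{Eq:hom}.

\Part{2}{The inhomogeneous solution}
Let $\mathcal U(t)g$ denote the homogeneous solution with data $(0,g)$. If $Pu=G$ with zero data, Duhamel's formula gives
\[
tu(t)=\int_0^t(t-t')\,\mathcal U(t-t')G(t')\dd t'+\int_0^t\mathcal U(t-t')\big[t'G(t')\big]\dd t'.
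\]
We apply Minkowski's inequality and \eqref{Eq:hom} to the first integral, and Lemma \ref{Le:LE} to the second. This gives
\[
\|t\js^{-2}u\|_{L^2_TL^2_w}\lesssim\Lambda^{3/2}\|\js G\|_{L^1_TL^2_w}+\Lambda^{1/2}\|tG\|_*\lesssim\Lambda^{3/2}\|\jt G\|_*.
\]

\Part{3}{Summation}
By Parts 1 and 2 and \eqref{Eq:LE}, each coefficient $u$ of $\psi/\phi$ satisfies
\[
\|\jt\js^{-2}u\|_{L^2_TL^2_w}\lesssim\Lambda^2\big(\mathcal I+e_0[u]+\|\jt Pu\|_*\big).
\]
We square and sum over $Y$. Multiplication by $\Lambda$ corresponds to the operator $1-\sum\Omega^2$. The terms with $W^{1/2}u(0)$ add up to the angular part of the gradient. Finally, $|\phi\,\partial_s(v/\phi)|\lesssim|\partial_sv|+\js^{-1}|v|$ by \eqref{Eq:g2}. This proves Lemma \ref{Le:lin}. \qed

\section{Global existence for $n\geq7$}\label{Se:4}

We now prove Theorem \ref{Th:M}. For small $|z|$, the graph is timelike and \eqref{Eq:main} is a quasilinear wave equation. By the standard local theory \cite[Section 6.4]{Ho} and finite speed of propagation, it has a unique local smooth solution, with compact support in space. The solution can be continued as long as
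\[
\mathcal E(t):=\big\||z|_N(t)\big\|
\]
stays small. We also set
\[
\mathcal K(t):=\big\|\js^{-2}|\psi|_{N-6}(t)\big\|.
\]
The following bound for the initial time derivatives is proved at the end of the section.

\begin{claim}\label{Cl:data}
If $\varepsilon_0$ is small, then $\big\|\js|\psi|_{N+1}(0)\big\|\lesssim\varepsilon$. In particular $\mathcal E(0)\lesssim\varepsilon$.
\end{claim}

We may assume $\varepsilon>0$. Suppose that the solution exists on $[0,T]$ and that
\begin{equation}\label{Eq:boot}
\sup_{[0,T]}\mathcal E\le\varepsilon^{1/2}.
\end{equation}
We will improve this to $\mathcal E\lesssim\varepsilon$, uniformly in $T$.

\Part{1}{Bounds for the nonlinearity}
Since $N/2+n\le N$, \eqref{Eq:Sob} and \eqref{Eq:boot} give $|z|_{N/2}\lesssim\varepsilon^{1/2}$. So Lemma \ref{Le:F} applies. Next we use \eqref{Eq:Sob} for $\js^{-2}Z^\alpha\psi$ with $|\alpha|\le N/2+1$. As $(n-1)/2\geq3$ and $N/2+1+n=N-6$, we find
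\begin{equation}\label{Eq:low}
\js|z|_{N/2}\lesssim\js|\psi|_{N/2+1}\lesssim\mathcal K.
\end{equation}
By \eqref{Eq:F1}, the function $F=F[\psi]$ therefore satisfies
\begin{equation}\label{Eq:FF}
\big\||F|_{N-1}\big\|\lesssim\varepsilon^{1/2}\mathcal E,\qquad \big\|\js|F|_{N-1}\big\|\lesssim\mathcal K\mathcal E.
\end{equation}

\Part{2}{Local decay}
We apply Lemma \ref{Le:lin} to $\Gamma^\alpha\psi$ with $|\alpha|\le N-5$, whose source is $\Gamma^\alpha F$. Together with \eqref{Eq:e1}, Claim \ref{Cl:data} and \eqref{Eq:FF}, this gives
\[
\|\jt\mathcal K\|_{L^2_T}\lesssim\varepsilon+\big\|\jt\js|F|_{N-1}\big\|_{L^2_TL^2}\lesssim\varepsilon+\varepsilon^{1/2}\|\jt\mathcal K\|_{L^2_T}.
\]
The left side is finite. Hence, for small $\varepsilon_0$,
\begin{equation}\label{Eq:K}
\int_0^T\mathcal K\dd t\lesssim\|\jt\mathcal K\|_{L^2_T}\lesssim\varepsilon.
\end{equation}

\Part{3}{Energy at the top order}
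For $v=\Gamma^\alpha\psi$ with $|\alpha|\le N$, we have
\[
\partial_t^2v+Hv-h^{ij}D_iD_jv=\mathcal R_\alpha,\qquad \|\mathcal R_\alpha\|\lesssim\mathcal K\mathcal E,
\]
by \eqref{Eq:F1} and \eqref{Eq:low}. Define
\[
E_\alpha=\int_\Sigma\Big((1-h^{00})v_t^2+|\nabla v|^2-|B|^2v^2+\sum_{i,j\geq1}h^{ij}D_ivD_jv\Big).
\]
By \eqref{Eq:coer} and the smallness of $h$, we have $E_\alpha\approx\|Dv\|^2$. Then \eqref{Eq:e2} and the first bound in \eqref{Eq:FF} give $\sum_{|\alpha|\le N}E_\alpha\approx\mathcal E^2$.

We multiply the equation for $v$ by $2v_t$ and integrate over $\Sigma$. The $D_i$ are skew-adjoint and commute with $\partial_t$, and $h$ is symmetric. It follows that
\[
\Big|\frac{\mathrm d}{\mathrm dt}E_\alpha\Big|\lesssim\|Dh\|_{L^\infty}\|Dv\|^2+\|\mathcal R_\alpha\|\|v_t\|\lesssim\mathcal K\mathcal E^2,
\]
where we used $|Dh|\lesssim|z|_1\lesssim\mathcal K$. Gronwall's inequality, \eqref{Eq:K} and Claim \ref{Cl:data} give $\mathcal E\lesssim\varepsilon$ on $[0,T]$. For small $\varepsilon_0$ this strictly improves \eqref{Eq:boot}. By continuity the solution is global, and \eqref{Eq:M1} holds.

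\Part{4}{Pointwise decay and scattering}
By \eqref{Eq:Sob} and the Sobolev inequality on $[t,t+1]$,
\[
\js^{\frac{n-5}2}|\psi|_{n+7}\lesssim\big\|\js^{-2}|\psi|_{N-7}(t)\big\|\lesssim\|\mathcal K\|_{L^2(t,t+1)}\lesssim\varepsilon\jt^{-1}.
\]
This is \eqref{Eq:M2}. Next, \eqref{Eq:FF} and \eqref{Eq:M1} give
\[
\int_t^\infty\|F\|\dd t'\lesssim\varepsilon\int_t^\infty\mathcal K\dd t'\lesssim\varepsilon^2\jt^{-1/2}.
\]
The linear flow preserves its energy, which is equivalent to $\|D\psi\|^2$ by \eqref{Eq:coer}. So the Duhamel integral converges at $t=\infty$ in the energy space. It defines $\psi_+$ and yields \eqref{Eq:M3}.

\medskip
It remains to prove Claim \ref{Cl:data}. Dividing \eqref{Eq:main} by $1-h^{00}$, we write it as
\[
\psi_{tt}=\mathcal G(X,\psi,D\psi,\bar DD\psi).
\]
Near the zero function, $\mathcal G$ has bounded derivatives in its unknown arguments and along $\bar Z$, and $\mathcal G(X,0)=0$. We argue by induction on the number of time derivatives. The terms with at most one time derivative are bounded by hypothesis.

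Assume the claimed bound for all derivatives of order at most $N+1$ that contain at most $j+1$ time derivatives. For $j+|\alpha|\le N-1$, the chain rule bounds $\partial_t^{j+2}\bar Z^\alpha\psi(0)$ by a sum of products of such derivatives. In each product, all factors except possibly one have order at most $N/2+1$. These factors are bounded by $C\varepsilon$, by \eqref{Eq:Sob} and the induction hypothesis. The remaining factor, multiplied by $\js$, has $L^2$ norm at most $C\varepsilon$. This proves the claim and completes the proof of Theorem \ref{Th:M}. \qed

\end{document}
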